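\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\X}{\widetilde X}
\newcommand{\Nb}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\dd}{\mathrm d}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\tr}{tr}

\title[On the entanglement cost of non-local quantum computation]{On the entanglement cost of non-local quantum computation: a polynomial bound for all channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quantum channel on $n+n$ qubits can be implemented, with error $\varepsilon$ in diamond norm, by two distant players who share $O(n(n+\log(1/\varepsilon))^2)$ EPR pairs and exchange one simultaneous message each. The best previous bound was exponential in $n$. Consequently, no one-round position verification scheme on a line resists attackers with polynomial entanglement and unrestricted messages. The proof rests on a dilation theorem for families of unitary representations, which we derive from Agol's theorem on cubulated hyperbolic groups.
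\end{abstract}

\maketitle

\section{Introduction and main results}

Many questions about the power of entanglement have been answered by translating them into other parts of mathematics. Operator spaces describe the values of nonlocal games \cite{PaVi,ReVi}, while group theory and complexity theory have settled different forms of Tsirelson's problem \cite{Slofstra,JNVWY}. In this line, Junge, Kubicki, Palazuelos and Villanueva \cite{JKPV} proved that, in quantum XOR games, entanglement never beats one-way classical communication by more than a constant factor. They also observed that the two resources together make the players as strong as a single party, since one player can teleport her question to the other. This costs one EPR pair per qubit.

The purpose of this paper is to show that little entanglement is still enough when both players must produce an output and their messages cross. In a \emph{non-local quantum computation}, Alice and Bob share EPR pairs and receive $n$ qubits each. They act locally, exchange one simultaneous message each, and act locally again. Their aim is to implement a given channel on the $2n$ qubits. The \emph{entanglement cost} is the number of EPR pairs; the local operations and the lengths of the quantum messages are not restricted.

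These protocols are the attacks on quantum position verification, and whether exponential entanglement is ever necessary is a central question of that subject \cite{BCF,BK,May}. Vaidman's method \cite{Vaidman,BCF} implements every channel at doubly exponential cost. Beigi and K\"onig \cite{BK} reduced this to a single exponential by port-based teleportation \cite{IH}. With the estimates of \cite{CLM}, their protocol uses $O(n2^{4n}/\varepsilon)$ EPR pairs for a unitary, and to our knowledge no subexponential bound was known (see \cite{FGMS,May}). Better protocols exist in special cases, such as circuits of low $T$-depth \cite{Speelman}. Very recently, Bogner \cite{Bogner} showed that linear entanglement suffices to route one qubit according to any Boolean function of two classical inputs. The known lower bounds for general protocols are linear \cite{BK,TFKW}. A Banach space programme towards exponential lower bounds was started in \cite{JKPP} and continued in \cite{MPP}.

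Our main technical result concerns representations of finite groups. It places an arbitrary family of representations inside a structure which is otherwise governed by one small group.

\begin{theorem}\label{T1}
Let $M,N\geq1$, $V=\F_2^M$ and $\ell=\lceil\log_2(N+1)\rceil$. There exist a $2$-group $G$ with $\log_2|G|\leq\ell(M^2+4M)$ and injective homomorphisms $\iota_1,\dots,\iota_N:V\to G$ with the following property. For every $d$ and all unitary representations $\pi_1,\dots,\pi_N$ of $V$ on $\C^d$, there are a finite dimensional Hilbert space $H$, a nonzero subspace $S=\C^d\otimes K$ of $H$, and unitary representations $A,B$ of $G$ on $H$ such that:
\begin{enumerate}
\item[(a)] $S$ is invariant under $A$, and $A$ acts on it as $1\otimes A_K$ for a representation $A_K$ on $K$;
\item[(b)] $B(g)S\perp S$ for every $g\neq1$;
\item[(c)] $B(\iota_y(t))$ commutes with $A(\iota_y(s))D_y(s)$ for all $y$ and all $s,t\in V$, where
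$$D_y(s)=(\pi_y(s)\otimes1_K)\oplus1_{S^\perp}.$$
\end{enumerate}
\end{theorem}

To prove Theorem \ref{T1} we encode the commutation relations in a negatively curved $2$-complex. We construct walls in it, in the spirit of Wise's work on small cancellation groups \cite{Wise}, so that Agol's theorem \cite{Agol} provides many finite covers. The space $H$ comes from a flat bundle over one of these covers with some vertices removed.

In a protocol, the players pay only for $\log_2|G|$, because Alice can prepare the space $H$ on her own. This gives our main application.

\begin{theorem}\label{T2}
Let $0<\varepsilon<1$. Every quantum channel on $n+n$ qubits can be implemented by a non-local quantum computation, with error at most $\varepsilon$ in diamond norm, using
$$O\big(n\,(n+\log(1/\varepsilon))^2\big)$$
EPR pairs. Bob's operation before the exchange does not depend on the channel, and his message is classical and of the same order of length.
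\end{theorem}

Hence, for small constant error, the worst-case entanglement cost lies between $\Omega(n)$ and $O(n^3)$. Some error is unavoidable with finite resources \cite{FGMS}. We stress that Alice's quantum message is finite but very long, and we have no explicit bound on it. The conjectured lower bounds of \cite{JKPP,MPP} count the dimension of her registers, and they remain open.

The closest earlier work is \cite{Bogner}, and our protocol has the same skeleton: Bob projects the shared state onto a coset which depends on his input, and Alice uses it to control operations on large registers of her own. There the cosets have two elements and the operations are Pauli matrices. Theorem \ref{T1} is what allows us to treat arbitrary quantum operations. The final decoding step is a version of port-based teleportation and of the convex split lemma \cite{ADJ}.

Section \ref{S2} constructs the group $G$ and collects the results we need from geometric group theory. Theorem \ref{T1} is proved in Section \ref{S3}, and Theorem \ref{T2} is deduced from it in Section \ref{S4}.

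\section{Preliminaries and some basic results}\label{S2}

Our references are \cite{BH} for spaces of non-positive curvature and \cite{Watrous} for quantum information.

\subsection{A small group with retractions}

Fix $M$, $N$, $V$ and $\ell$ as in Theorem \ref{T1}. We identify the indices $y$, which we call \emph{colours}, with $N$ distinct nonzero elements of the field $\K=\F_{2^\ell}$. In this subsection tensor products are over $\F_2$. Define a bilinear map on $V\otimes\K^4$, with values in $V\otimes V\otimes\K$, by
$$b\big(s\otimes(k_0,k_1,k_2,k_3),\,t\otimes(k_0',k_1',k_2',k_3')\big)=s\otimes t\otimes(k_2k_0'+k_1k_1').$$
The rule $(a,c)(a',c')=(a+a',c+c'+b(a,a'))$ makes $(V\otimes\K^4)\times(V\otimes V\otimes\K)$ a group of order $2^{\ell(M^2+4M)}$. Put $\nu(y)=(1,y,y^2,y^3)$ and $\iota_y(t)=(t\otimes\nu(y),0)$. Then
\begin{equation}\label{word}
\iota_{y_1}(t_1)\cdots\iota_{y_r}(t_r)=\Big(\sum_it_i\otimes\nu(y_i),\ \sum_{i<j}t_i\otimes t_j\otimes y_i(y_i+y_j)\Big).
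\end{equation}
In particular, each $\iota_y$ is an injective homomorphism. Let $V_y=\iota_y(V)$, and let $G$ be the group generated by the $V_y$. For a subspace $U\subset V$, let $G_U$ be the subgroup generated by the $\iota_y(U)$. By (\ref{word}), every linear map $p:V\to V$ induces an endomorphism of $G$, also denoted by $p$, with $p(\iota_y(t))=\iota_y(pt)$.

The word in (\ref{word}) is \emph{reduced} if all $t_i\neq0$ and consecutive colours are different.

\begin{lemma}\label{short}
Let $\xi\in V^*$. If a reduced word of length $1\leq r\leq4$ represents an element of $G_{\ker\xi}$, then $\xi(t_i)=0$ for all $i$. In particular, no such word represents $1$.
\end{lemma}

\begin{proof}
Suppose not. After removing letters of $G_{\ker\xi}$ from both ends, we may assume that $\xi(t_1)=\xi(t_r)=1$. Call the element $(a,c)$. Applying $\xi$ to the first tensor factor annihilates both $a$ and $c$. Since any four of the vectors $\nu(y)$ are linearly independent, each colour occurs an even number of times among the indices with $\xi(t_i)=1$. This leaves two cases.

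In the first case these indices are $1$ and $r$, with $r\in\{3,4\}$ and $y_1=y_r$. Applying $\xi$ to $c$ gives
$$\sum_{1<j<r}t_j\otimes y_1(y_1+y_j).$$
The sum has one or two terms, and their second factors are nonzero and distinct, hence independent over $\F_2$. So it is nonzero.

In the second case $r=4$, all $\xi(t_i)=1$, $y_1=y_3$ and $y_2=y_4$. Applying $\xi\otimes\xi$ to $c$ gives $(y_1+y_2)^2\neq0$. Both cases are contradictory. For the last assertion, choose $\xi$ with $\xi(t_1)=1$.
\end{proof}

\begin{lemma}\label{span}
Let $y$ be a colour and let $w\in G$ satisfy $w\notin V_yV_z$ for every colour $z$. Then the functionals $\xi$ such that $w\in V_yG_{\ker\xi}V_z$ for some $z$ do not span $V^*$.
\end{lemma}

\begin{proof}
Call a subspace $U$ admissible if $w\in V_yG_UV_z$ for some $z$. We claim that $U\cap U'$ is admissible whenever $U$ and $U'$ are admissible and $U+U'=V$. If the functionals in the statement contained a basis, repeated use of the claim would make $\{0\}$ admissible, against the hypothesis.

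Write $U=(U\cap U')\oplus Q'$ and $U'=(U\cap U')\oplus Q$. Let $p$ be the projection onto $U$ along $Q$, and $p'$ the projection onto $U'$ along $Q'$. Admissibility gives
$$w=\iota_y(s)\,p(w)\,\iota_z(t)=\iota_y(s')\,p'(w)\,\iota_{z'}(t'),\qquad s,t\in Q,\quad s',t'\in Q'.$$
Apply $p$ to the second expression and substitute in the first, and then do the same with the roles exchanged. Since $pp'=p'p$, we obtain
$$w=\iota_y(s+s')\,pp'(w)\,\iota_{z'}(t')\iota_z(t)=\iota_y(s+s')\,pp'(w)\,\iota_z(t)\iota_{z'}(t').$$
Thus $\iota_z(t)$ and $\iota_{z'}(t')$ commute. By Lemma \ref{short}, either $t=0$, or $t'=0$, or $z=z'$. Their product therefore lies in a single $V_{z''}$. As $pp'(w)\in G_{U\cap U'}$, the claim follows.
\end{proof}

\subsection{Negatively curved complexes}

Let $X$ be a finite connected complex made of hyperbolic triangles. The link of a vertex is the metric graph of directions at that vertex, where each edge has the length of the corresponding angle. Suppose that no link contains a cycle of length less than $2\pi$. Then the universal cover $\X$ is CAT$(-1)$ \cite[Chapters II.4 and II.5]{BH}. In particular $\X$ is contractible and $\pi_1(X)$ is hyperbolic. We use three standard facts.

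\begin{enumerate}
\item[(N1)] The two directions of a geodesic at a vertex in its interior are at distance at least $\pi$ in the link.
\item[(N2)] Call a subgraph of a link \emph{$\pi$-convex} if it contains every geodesic of length less than $\pi$ between two of its points. Let $Y$ be a connected triangle complex with a map to $\X$ which is isometric on triangles and embeds each link as a $\pi$-convex subgraph. This map is a local isometry, and hence an embedding with convex image \cite[Proposition II.4.14]{BH}.
\item[(N3)] The angle under which a convex set is seen from a point at distance $r$ tends to zero, uniformly, as $r\to\infty$. This follows by comparison with the hyperbolic plane.
\end{enumerate}

\subsection{Walls and separability}

The next result is Sageev's construction together with its finiteness properties; see \cite{Sageev,GMRS} and \cite[Sections 5 and 7]{HrW}.

\begin{theorem}\label{Sageev}
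Let a hyperbolic group $\Gamma$ act freely and cocompactly on a connected graph. Consider a $\Gamma$-invariant family of partitions of the vertices into two nonempty sets. Suppose that each edge is cut by finitely many of them, that their stabilizers are quasiconvex, and that the number of partitions separating two vertices tends to infinity with their distance. Then $\Gamma$ acts properly and cocompactly on a CAT$(0)$ cube complex.
\end{theorem}

By Agol's theorem \cite{Agol}, such a group is virtually special in the sense of Haglund and Wise \cite{HaW}. We need the following two consequences.

\begin{theorem}\label{Agol}
Let $\Gamma$ be a hyperbolic group acting properly and cocompactly on a CAT$(0)$ cube complex.
\begin{enumerate}
\item[(i)] If $R,R'$ are quasiconvex subgroups and $\gamma\in\Gamma$, then $R'\gamma R$ is closed in the profinite topology.
\item[(ii)] If $\Gamma'\leq\Gamma$ has finite index, every class in $H^2(\Gamma';V)$ restricts to zero on a subgroup of finite index.
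\end{enumerate}
\end{theorem}

Quasiconvex subgroups are separable by \cite{Agol,HaW}, and (i) is then Minasyan's theorem \cite{Minasyan}. Part (ii) is the degree two case of the fact that virtually compact special groups are good in the sense of Serre \cite{Schreve}.

Suppose that such a group $\Gamma$ acts freely and cocompactly on a simplicial complex. We call a nonempty subcomplex \emph{tame} if a quasiconvex subgroup preserves it and acts cocompactly on it. Finite subcomplexes are tame, with the trivial subgroup.

\begin{lemma}\label{sep}
Let $Y$ and $Y'$ be tame, with subgroups $R$ and $R'$.
\begin{enumerate}
\item[(i)] If $Y\cap Y'=\emptyset$, then $\Gamma'Y\cap Y'=\emptyset$ for some finite index subgroup $\Gamma'$.
\item[(ii)] There is a finite index subgroup $\Gamma'$ such that $\gamma\in\Gamma'$ and $\gamma Y\cap Y\neq\emptyset$ imply $\gamma\in R$.
\end{enumerate}
\end{lemma}

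\begin{proof}
By cocompactness, $\{\gamma:\gamma Y\cap Y'\neq\emptyset\}$ is a finite union of double cosets $R'\gamma R$, so it is closed. In (i) it does not contain $1$, and therefore it misses a finite index subgroup. For (ii), take $Y'=Y$ and discard the double coset $R$.
\end{proof}

\section{Main result}\label{S3}

This section proves Theorem \ref{T1} for the group $G$ constructed above. Before starting, let us explain the plan. We build a complex whose vertices impose the relations of $G$ and whose cells impose the commutation relations. A flat bundle over a finite cover then gives two representations of $G$. We want the bundle to have the holonomy prescribed by the $\pi_y$ around some of the vertices. For one colour this is a problem in abelian cohomology. Different colours do not commute, so we will solve their problems in disjoint regions.

A coset $\lambda V_y$ is called a \emph{block} of colour $y$. Consider the complete bipartite graph with vertices $\mathsf a_g$ and $\mathsf b_\lambda$, for $g,\lambda\in G$. We call them \emph{corners} of type $A$ and of type $B$, and we call the edge $[\lambda,g]$ from $\mathsf b_\lambda$ to $\mathsf a_g$ an \emph{arc}. For each ordered pair of blocks $\beta,\beta'$ of the same colour $y$, attach a cone over the subgraph with arcs $[\lambda,g]$, $\lambda\in\beta$, $g\in\beta'$. This cone is a \emph{cell} of colour $y$. The group $V\times V$ acts simply transitively on its arcs by
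$$[\lambda,g]\cdot(s,t)=[\lambda\iota_y(s),\,g\iota_y(t)].$$
Thus $e\cdot(s,0)$ has the same corner of type $A$ as $e$, and $e\cdot(0,t)$ has the same corner of type $B$.

Call the resulting complex $X$. Make each of its triangles hyperbolic, with angle $\pi/2$ at the centre of the cell and angle $\alpha=\pi/5$ at the two corners. The link of a centre is a complete bipartite graph with edges of length $\pi/2$. The link of every corner is the incidence graph $L$, with edges of length $\alpha$, whose vertices are the \emph{points} of $G$ and the blocks. For $\xi\in V^*\setminus\{0\}$ and a coset $P=\lambda G_{\ker\xi}$, let $L_P\subset L$ be the union of the closed stars of the blocks which meet $P$.

\begin{lemma}\label{link}
\begin{enumerate}
\item[(i)] Every cycle of $L$ has at least ten edges.
\item[(ii)] A block which meets $P$ does so in exactly half of its points, and a point outside $P$ lies in at most one such block. Moreover, $L_P$ is $\pi$-convex.
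\item[(iii)] Let $\beta$ be a block and let $x\in L$ satisfy $\dist(x,\beta)\geq4\alpha$. There is a proper subspace $\Xi\subset V^*$ such that, for $\xi\notin\Xi$, we have $x\notin L_P$ for both cosets $P$ of $G_{\ker\xi}$ which meet $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path without backtracking between two points, passing through $r$ blocks, spells a reduced word of length $r$. So (i) and the first sentence of (ii) follow from Lemma \ref{short}.

If $L_P$ were not $\pi$-convex, two of its vertices would be joined by a path of at most four edges, none of them in $L_P$. Its ends would be points outside $P$, since $L_P$ contains all edges at its other vertices. Prolong the path by two edges at each end to reach $P$. This gives a reduced word of length at most four in $G_{\ker\xi}$ whose first letter is not in $G_{\ker\xi}$, contradicting Lemma \ref{short}.

For (iii), put $\lambda'=x$ if $x$ is a point of $G$. Otherwise $x$ lies in the open star of a block $\beta'$ with $\dist(\beta',\beta)\geq4\alpha$. By (i), at most one point of $\beta'$ is at distance $3\alpha$ from $\beta$; let $\lambda'$ be another one. In both cases $\dist(\lambda',\beta)\geq5\alpha$, and $x\in L_P$ implies $\lambda'\in L_P$. Write $\beta=\lambda V_y$ and $w=\lambda^{-1}\lambda'$. The distance bound says that $w\notin V_yV_z$ for all $z$. If $\lambda'\in L_P$ and $P$ meets $\beta$, then $w\in V_yG_{\ker\xi}V_z$ for some $z$. Now apply Lemma \ref{span}.
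\end{proof}

By Lemma \ref{link}(i), the universal cover $\X$ is CAT$(-1)$ and $\Gamma=\pi_1(X)$ is hyperbolic. We use the words corner, arc and cell also in covers of $X$. The cells of $\X$ are convex, by (N2) and Lemma \ref{link}(i).

Fix nonzero $\xi,\xi'\in V^*$. The subgroup $\{(s,t):\xi(s)=\xi'(t)\}$ has two orbits on the arcs of each cell, which we call its \emph{halves}. A \emph{wall} of type $(\xi,\xi')$ is a minimal nonempty set $W$ of arcs of $\X$ such that every half with an arc in $W$ is contained in $W$. Its \emph{carrier} $\Nb(W)$ is the union of the cells which have an arc in $W$. Each arc lies in exactly one wall of each type.

\begin{lemma}\label{wall}
Let $W$ be a wall.
\begin{enumerate}
\item[(i)] $\Nb(W)$ is convex and $W$ contains exactly one half of each of its cells. An arc outside $W$ lies in at most one cell of $\Nb(W)$. The link of $\Nb(W)$ at a corner is $L_P$ for a single coset $P$, of $G_{\ker\xi}$ in type $A$ and of $G_{\ker\xi'}$ in type $B$.
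\item[(ii)] There is a function $\side$ from the corners to $\{0,1\}$ which changes exactly along the arcs of $W$. Let $W^i$ be the union of $\Nb(W)$ and of the cells all of whose corners have side $i$. The \emph{half-spaces} $W^0$ and $W^1$ are convex, cover $\X$, and intersect in $\Nb(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a copy of a cell for each of its halves contained in $W$, and glue these copies along the arcs of those halves. The resulting complex is connected and maps onto $\Nb(W)$. At a centre it has the full link. At a corner, its link consists of the stars of the blocks meeting a coset $P$, glued at the points of $P$. By Lemma \ref{link}(ii), this link embeds as the $\pi$-convex subgraph $L_P$. So the map is an embedding with convex image by (N2), which proves (i).

Every $4$-cycle in the boundary of a cell now contains an even number of arcs of $W$. Since $\X$ is simply connected, the same holds for every cycle of arcs, and this defines $\side$. It is constant on the corners of each cell outside the carrier, and two cells which meet share a corner. Hence the closed sets $W^0,W^1$ cover $\X$ and intersect in $\Nb(W)$. A geodesic which left $W^i$ and came back would leave $\Nb(W)$ and come back, which is impossible.
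\end{proof}

\begin{lemma}\label{proper}
The number of walls separating two corners of $\X$ tends to infinity with their distance.
\end{lemma}

\begin{proof}
Let $c$ be the geodesic between the two corners and let $\varrho$ be the diameter of a cell. Let $I\subset c$ be a segment of length $5\varrho$, at distance more than $2\varrho$ from the ends of $c$. We will find a segment $J\subset c$ meeting $I$, of length at most $2\varrho$, and a wall $W$ such that $J\subset\Nb(W)$ and $c$ leaves $\Nb(W)$ at the two ends of $J$ on opposite sides. By convexity $c\cap\Nb(W)=J$, so $W$ separates the ends of $c$. Distant segments $I$ give different walls, and the lemma follows.

By Lemma \ref{wall}, there are two ways of recognizing an exit. If $c$ passes from a cell of the carrier to another cell through the interior of an arc $e\notin W$, it leaves the carrier on the side of the endpoints of $e$. If $c$ departs from a corner $v$ in a direction outside the link of the carrier, it leaves on the side of $v$.

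\emph{Case 1: $I$ contains a corner $v$.} By symmetry, let $v$ be of type $A$. Let $C$ be a cell containing the part of $c$ just after $v$, let $\beta$ be its block in the link of $v$, and put $J=c\cap C$. By (N1), the backward direction of $c$ at $v$ is at distance at least $4\alpha$ from $\beta$. Let $\Xi$ be given by Lemma \ref{link}(iii). For any wall through $C$ with $\xi\notin\Xi$, the geodesic leaves the carrier backwards at $v$. There are three possibilities for the other end of $J$.
\begin{itemize}
\item It is an interior point of an arc $e$. Then $v\notin e$, since otherwise $c$ would run along all of $e$. Write $e=e'\cdot(0,t)$ with $v\in e'$ and $t\neq0$. Take the wall through $e'$ with $\xi\notin\Xi$ and $\xi'(t)=1$. Then $e\notin W$, and the endpoints of $e$ are on the side opposite to $v$.
\item It is a corner $v'$ of type $B$. The forward direction at $v'$ gives a proper subspace $\Xi'$ in the same way. Take the wall through the arc $vv'$ with $\xi\notin\Xi$ and $\xi'\notin\Xi'$.
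\item It is a corner $v'$ of type $A$, which again gives a proper subspace $\Xi'$. Choose arcs $e\ni v$ and $e\cdot(0,t)\ni v'$ in $C$. A vector space is not the union of two proper subspaces, so we can take the wall through $e$ with $\xi\notin\Xi\cup\Xi'$ and $\xi'(t)=1$. Then $v$ and $v'$ have opposite sides.
\end{itemize}

\emph{Case 2: $I$ contains no corner.} Then $I$ crosses arcs $e_1,\dots,e_r$ at interior points, changing cell each time, and $e_j\neq e_{j+1}$ lie in a common cell.

Suppose that $e_j$ and $e_{j+1}$ are disjoint for some $j$. Then $e_{j+1}=e_j\cdot(s,t)$ with $s,t\neq0$. Choose $\xi(s)=\xi'(t)=1$ and take the wall through $e_j\cdot(s,0)$. It contains neither $e_j$ nor $e_{j+1}$, and they lie on opposite sides. We let $J$ run from $e_j$ to $e_{j+1}$.

Otherwise $e_j$ and $e_{j+1}$ share a corner $v_j$ for every $j$. The $v_j$ are not all equal, since that would force $I$ to have length at most $4\varrho$. So, for some $j$, the corners $v_j$ and $v_{j+1}$ are the two ends of $e_{j+1}$. The arcs $e_j$ and $e_{j+2}$ are then $e_{j+1}\cdot(s,0)$ and $e_{j+1}\cdot(0,t)$ in some order, each in its own cell, with $s,t\neq0$. Take the wall through $e_{j+1}$ with $\xi(s)=\xi'(t)=1$. The geodesic leaves its carrier at $e_j$ on the side of $v_j$, and at $e_{j+2}$ on the side of $v_{j+1}$.
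\end{proof}

Each cell meets finitely many carriers, so the stabilizer of a wall acts cocompactly on its carrier. The carrier is convex, so the stabilizer is quasiconvex. Therefore Theorem \ref{Sageev} applies to the graph of arcs, and \emph{Theorem \ref{Agol} and Lemma \ref{sep} hold for $\Gamma$}.

We can now state the key proposition. Recall that a flat unitary bundle assigns a Hilbert space to each point and a unitary transport to each homotopy class of paths. A cell with any set of corners removed is contractible, so transport inside it is unambiguous.

\begin{prop}\label{bundle}
Let $o$ be a corner of $\X$ of type $A$. There are finite index subgroups $\Gamma_2\leq\Gamma_1\leq\Gamma$ with the following property. For all unitary representations $\pi_y$ of $V$ on $\C^d$, there is a flat unitary bundle of rank $d$ over $\Gamma_2\backslash(\X\setminus\Gamma_1o)$ such that, at each removed corner, the fibres over the midpoints of its arcs can be identified with $\C^d$ so that transport from $e$ to $e\cdot(s,0)$ inside a cell of colour $y$ is $\pi_y(s)$.
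\end{prop}

Put $\delta=\alpha/4$. Fix a $\Gamma$-invariant subdivision $\T$ of $\X$ into geodesic triangles such that every simplex not containing $o$ is seen from $o$ under an angle less than $\delta$. To obtain it, choose small disjoint polygonal neighbourhoods of the points of $\Gamma o$, triangulate their complement with a mesh much smaller than their radius, and cone off. From now on, edges and triangles are those of $\T$. Cochains take values in $V$, so orientations play no role, and $\dd$ denotes the coboundary.

The following lemma confines the solution of an abelian problem to a half-space.

\begin{lemma}\label{confine}
Let $W$ be a wall and let $\Delta\subset W^i$ be a triangle disjoint from $\Nb(W)$. There are a finite index subgroup $\Gamma_0$ and a tame subcomplex $Y$, with $\Delta\subset Y\subset W^i$, satisfying the following. For each finite index subgroup $\Gamma_1\leq\Gamma_0$ and each $2$-cochain $\kappa$ supported on $\Delta$, there is a $1$-cochain $\theta$, invariant under a finite index subgroup, such that
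\begin{equation}\label{primitive}
\dd\theta=\sum_{\gamma\in\Gamma_1}\gamma\kappa,
\end{equation}
and every triangle with an edge in the support of $\theta$ lies in $\Gamma_1Y$.
\end{lemma}

\begin{proof}
By Lemma \ref{sep}, choose $\Gamma_0$ so that the carriers of distinct walls in $\Gamma_0W$ are pairwise disjoint and miss $\Delta$. In this proof, ``carrier'' refers to these only. Let $Y$ be the intersection, over the walls in $\Gamma_0W$, of the half-spaces containing $\Delta$. It is a convex subcomplex.

Each $\Gamma_0$-translate of $Y$ is given by a choice of one half-space for every wall in $\Gamma_0W$. If the translate meets a given cell, the choice is forced for all but finitely many walls. So the translates form a locally finite family, and the stabilizer of $Y$ in $\Gamma_0$ acts cocompactly on $Y$. Thus $Y$ is tame.

The right side of (\ref{primitive}) is a $2$-cocycle on the aspherical $2$-complex $\Gamma_1\backslash\X$. By Theorem \ref{Agol}(ii), it equals $\dd\theta_0$ for a cochain $\theta_0$ which is invariant under a finite index subgroup $\Gamma'\leq\Gamma_1$.

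We next make $\theta_0$ vanish on the carriers. On each of them $\theta_0$ is a cocycle, hence equal to $\dd f$ for a function $f$ on its vertices. Let $R$ be the stabilizer of the carrier in $\Gamma'$. For $\gamma\in R$ the function $\gamma f-f$ is constant, so $f$ is invariant under a finite index subgroup $R_0\leq R$. The set $R\setminus R_0$ is closed by Theorem \ref{Agol}(i), and there are finitely many $\Gamma'$-orbits of carriers. Hence there is a normal finite index subgroup $\Gamma''\leq\Gamma'$ with $\Gamma''\cap R\subset R_0$ for every carrier. Choose $f$ on one carrier in each $\Gamma''$-orbit, translate it by $\Gamma''$, and extend it by zero. Then $\theta_1=\theta_0-\dd f$ is $\Gamma''$-invariant, satisfies (\ref{primitive}), and vanishes on all carriers.

Let $\theta$ be equal to $\theta_1$ on the edges contained in $\Gamma_1Y$, and zero on the others. An edge outside the carriers lies in the same half-spaces as every triangle containing it. So a triangle not contained in $\Gamma_1Y$ has no edge in the support of $\theta$, and both sides of (\ref{primitive}) vanish on it. On the other triangles, $\dd\theta=\dd\theta_1$.
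\end{proof}

\begin{proof}[Proof of Proposition \ref{bundle}]
For $x\neq o$, let $\dir(x)\in L$ be the direction at $o$ of the geodesic to $x$. Let $\mathrm{St}$ be the closed star of $o$ in $\T$.

\emph{Step 1: one cocycle for each block.} Let $\beta=\lambda V_y$ be a block, with $\lambda$ fixed. Define $f_\beta$ on the open star of $\beta$ in $L$ by $f_\beta(\beta)=0$, and $f_\beta=s$ on the open edge from $\beta$ to $\lambda\iota_y(s)$. For an edge $xx'$ not containing $o$, put
$$u_\beta(xx')=f_\beta(\dir(x))+f_\beta(\dir(x'))$$
if both directions lie in that open star. Let $u_\beta$ be zero on all other edges.

If $u_\beta(xx')\neq0$, the shortest path between the two directions passes through $\beta$. A triangle which contains such an edge but not $o$ therefore has all its directions within $2\delta$ of $\beta$, and $\dd u_\beta$ vanishes on it. Hence $\dd u_\beta=0$ on all triangles not containing $o$. Moreover, the sum of $u_\beta$ along the boundary of $\mathrm{St}$, from the direction $\lambda'\in\beta$ through $\beta$ to the direction $\lambda'\iota_y(s)$, telescopes to $s$.

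\emph{Step 2: truncation.} By (N3), choose $r_1$ so that the ball of radius $r_1$ about $o$ contains $\mathrm{St}$, and every convex set outside this ball is seen from $o$ under an angle less than $\delta$. Finitely many carriers meet the ball, and boundedly many meet any cell. By Lemma \ref{proper}, there is then $r_2>r_1$ such that every triangle $\Delta$ not contained in the ball of radius $r_2$ lies in a half-space which misses the ball of radius $r_1$, and whose carrier misses $\Delta$.

Let $u_\beta'$ be the restriction of $u_\beta$ to the edges contained in the ball of radius $r_2$. Let $T_\beta$ be the finite union of the triangles which do not contain $o$ and have an edge in the support of $u_\beta'$. On the triangles not containing $o$ we can write
$$\dd u_\beta'=\sum_{\Delta\in\mathcal D_\beta}\kappa_\Delta,$$
where $\kappa_\Delta$ is supported on $\Delta$, and $\mathcal D_\beta$ is the set of triangles of $T_\beta$ not contained in the ball of radius $r_2$. Apply Lemma \ref{confine} to each of them, with the half-space just found, and call the resulting tame complex $Y_\Delta$. Put
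$$Z_\beta=T_\beta\cup\bigcup_{\Delta\in\mathcal D_\beta}Y_\Delta.$$
All directions of $Z_\beta$ are within $3\delta<\alpha$ of $\beta$. Different blocks are at distance at least $2\alpha$, so the sets $Z_\beta$ are pairwise disjoint.

\emph{Step 3: separation.} Each $Z_\beta$ is a finite union of tame complexes. By Lemma \ref{sep}, there is a finite index subgroup $\Gamma_1$, contained in all the subgroups $\Gamma_0$ from Step 2, such that:
\begin{itemize}
\item the sets $\Gamma_1Z_\beta$ are pairwise disjoint;
\item $\mathrm{St}$ meets no $\Gamma_1Y_\Delta$, and no $\gamma T_\beta$ or $\gamma\mathrm{St}$ with $1\neq\gamma\in\Gamma_1$.
\end{itemize}
Let $\theta_\Delta$ be given by Lemma \ref{confine} for $\Gamma_1$ and $\kappa_\Delta$, and define
$$U_\beta=\sum_{\gamma\in\Gamma_1}\gamma u_\beta'+\sum_{\Delta\in\mathcal D_\beta}\theta_\Delta.$$
These cochains are invariant under a common finite index subgroup $\Gamma_2\leq\Gamma_1$. Let $\T^\circ$ consist of the simplices which contain no point of $\Gamma_1o$; it is a deformation retract of $\X\setminus\Gamma_1o$. Since $V$ has characteristic two, $\dd U_\beta=0$ on $\T^\circ$. A triangle of $\T^\circ$ with an edge in the support of $U_\beta$ lies in $\Gamma_1Z_\beta$, so this happens for at most one $\beta$. Finally, $U_\beta=\gamma u_\beta$ on $\gamma\mathrm{St}$ for every $\gamma\in\Gamma_1$.

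\emph{Step 4: the bundle.} Let $y(\beta)$ be the colour of $\beta$. Put a copy of $\C^d$ at each vertex of $\T^\circ$, and define transport along an edge $xx'$ as
$$\prod_\beta\pi_{y(\beta)}\big(U_\beta(xx')\big).$$
Only one block contributes on each triangle of $\T^\circ$, and its cochain is a cocycle there. So transport around every triangle is trivial, and we obtain a $\Gamma_2$-equivariant flat bundle.

At a removed corner $\gamma o$, identify the fibre over the midpoint of each arc with $\C^d$ by transport along the arc to the boundary of $\gamma\mathrm{St}$. Transport inside a cell can be computed along that boundary, where it equals $\pi_y(s)$ by Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $X'=\Gamma_2\backslash\X$, and take the bundle of Proposition \ref{bundle}. Let $H$ be the direct sum of its fibres over the midpoints of the arcs of $X'$. Every arc $e$ lies in exactly one cell of each colour $y$. Let $A_y(s)$ and $B_y(t)$ be the unitaries on $H$ given by transport inside that cell from $e$ to $e\cdot(s,0)$ and to $e\cdot(0,t)$, respectively. Since transport inside a cell is unambiguous, $A_y(s)$ commutes with $B_y(t)$.

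The arcs at any corner are indexed by $G$. If the corner has not been removed, transport along the arcs identifies the sum of their fibres with $\C^d\otimes\ell_2(G)$. There $A_y(s)$, in type $A$, or $B_y(s)$, in type $B$, acts as $1\otimes\mathsf r(\iota_y(s))$, where $\mathsf r$ is the right regular representation. No corner of type $B$ has been removed. Hence there is a representation $B$ of $G$ on $H$ with $B(\iota_y(t))=B_y(t)$.

At a removed corner, Proposition \ref{bundle} identifies the sum of the fibres with $\C^d\otimes\ell_2(G)$ in such a way that $A_y(s)$ acts as $\pi_y(s)\otimes\mathsf r(\iota_y(s))$. Let $S=\C^d\otimes K$ be the sum of these spaces over the removed corners. Let $A$ act as $1\otimes\mathsf r$ at every corner of type $A$, removed or not. Then (a) holds, and $A_y(s)=A(\iota_y(s))D_y(s)$, which gives (c).

All removed corners lie over a single corner $\mathsf a_{g_0}$ of $X$. So $S$ is supported on arcs lying over arcs of the form $[\lambda,g_0]$, while $B(g)S$ is supported over arcs of the form $[\lambda,g_0g^{-1}]$. This proves (b).
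\end{proof}

\section{Non-local quantum computation via group representations}\label{S4}

We first treat a task in which Alice holds a quantum system and Bob alone knows which measurement should be made on it. Note that $\log_2|G|$ EPR pairs form a maximally entangled state on $\ell_2(G)\otimes\ell_2(G)$.

\begin{prop}\label{measure}
For $y=1,\dots,N$, let $(\Pi_{y,w})_{w\in V}$ be a projective measurement on $\C^d$. Suppose that Alice receives a system $\C^d$ and Bob receives $y$. There is a protocol with $2\log_2|G|$ EPR pairs and one simultaneous exchange which, for every $y$, implements the isometry
$$\psi\longmapsto\sum_{w\in V}\ket w_{\mathrm{Alice}}\otimes(\Pi_{y,w}\psi)_{\mathrm{Bob}}$$
with error at most $5d\,2^{-M/6}$ in diamond norm.
\end{prop}

\begin{proof}
Apply Theorem \ref{T1} to $\pi_y(s)=\sum_w(-1)^{s\cdot w}\Pi_{y,w}$. Put $q=2^M$ and $\eta=\dim S/\dim H$. By (b), $\eta\leq1/|G|\leq1/q$, so we can choose an integer $k$ with
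\begin{equation}\label{choice}
q^{-1/3}\leq k\eta\leq2q^{-1/3}.
\end{equation}
Let $F=H^{\otimes k}$, and denote $k$-th tensor powers of operators by bold letters. For a space $Z$, write $\Phi_Z\in Z\otimes\overline Z$ for the maximally entangled vector and $\tau_Z$ for the maximally mixed state. Let $E=\C^k\otimes(\overline K\oplus\overline{S^\perp})^{\otimes k}$, and define an isometry $J:\C^d\to F\otimes E$ by
$$J\psi=\frac1{\sqrt k}\sum_{i=1}^k\ket i\otimes(\psi\otimes\Phi_K)_i\otimes\bigotimes_{j\neq i}(\Phi_{S^\perp})_j.$$
Thus the input is placed in the subspace $S$ of one slot, and the other slots hold decoys in $S^\perp$. We have
\begin{equation}\label{intertwine}
\mathbf D_y(s)J=J\pi_y(s),\qquad\mathbf A(g)J=A^E(g)J,
\end{equation}
where $A^E(g)$ is a unitary acting on $E$ alone. The second identity follows from (a), by moving operators across the maximally entangled vectors.

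\emph{Before the exchange.} The players share two maximally entangled states on $\ell_2(G)\otimes\ell_2(G)$. Alice applies $J$. Controlled on the basis state $\ket\lambda\ket g$ of her two halves, she then applies $\mathbf B(g)\mathbf A(\lambda)$ to $F$. She keeps $F$ and the first control register, and she sends $E$ and the second control register to Bob.

Bob measures his halves in the orthonormal bases
$$\frac1{\sqrt q}\sum_{s\in V}(-1)^{\chi\cdot s}\ket{\iota_y(s)\lambda_0},\qquad\frac1{\sqrt q}\sum_{t\in V}(-1)^{\chi'\cdot t}\ket{g_0\iota_y(t)}.$$
Here $\chi,\chi'\in V$, and $\lambda_0$ and $g_0$ run over representatives of the cosets $V_y\lambda$ and $gV_y$. He sends $y$ and the outcomes to Alice, keeping a copy. The outcomes are uniformly distributed, and the resulting state is
$$\frac1q\sum_{s,t}(-1)^{\chi\cdot s+\chi'\cdot t}\ket{\iota_y(s)\lambda_0}\ket{g_0\iota_y(t)}\otimes\mathbf B(g_0)\mathbf B(\iota_y(t))\mathbf A(\iota_y(s))\mathbf A(\lambda_0)J\psi.$$

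\emph{After the exchange.} Alice undoes $\mathbf B(g_0)$. Bob undoes $\mathbf A(\lambda_0)$ by acting on $E$, using (\ref{intertwine}). Each player removes the sign and relabels the control register that he or she holds. The state becomes
$$\frac1q\sum_{s,t}\ket s_{\mathrm{Alice}}\ket t_{\mathrm{Bob}}\otimes\mathbf B(\iota_y(t))\mathbf A(\iota_y(s))J\psi.$$
Controlled on $s$, Alice applies the inverse of $\mathbf A(\iota_y(s))\mathbf D_y(s)$. By (c), this operator commutes with $\mathbf B(\iota_y(t))$. Using (\ref{intertwine}) and $D_y(s)^2=1$, the state is now
$$\frac1{\sqrt q}\sum_s\ket s\otimes\Theta\pi_y(s)\psi,\qquad\text{where}\quad\Theta=\frac1{\sqrt q}\sum_t\ket t\otimes\mathbf B(\iota_y(t))J.$$
Hadamard gates on $s$ turn it into $\sum_w\ket w\otimes\Theta\Pi_{y,w}\psi$. So far the protocol is exact. It remains to show that Bob, who holds $t$ and $E$, can approximately invert the isometry $\Theta$.

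\emph{Decoding.} Apply $\Theta$ to one half of $\Phi_{\C^d}$, and let $\omega$ be the resulting state of the other half, called the reference, together with $F$. It is the average over $i$ and $t$ of
$$\mathbf B(\iota_y(t))\Big[\big(|\Phi_{\C^d}\rangle\langle\Phi_{\C^d}|\otimes\tau_K\big)_{\mathrm{ref},i}\otimes\tau_{S^\perp}^{\otimes(k-1)}\Big]\mathbf B(\iota_y(t))^*.$$
Since $\|\tau_{S^\perp}-\tau_H\|_1=2\eta$, the state $\omega$ is within $2k\eta$ in trace norm of
$$\omega'=\frac1k\sum_i\varphi_{\mathrm{ref},i}\otimes\tau_H^{\otimes(k-1)},\qquad\varphi=\frac1q\sum_tB(\iota_y(t))\big(|\Phi_{\C^d}\rangle\langle\Phi_{\C^d}|\otimes\tau_K\big)B(\iota_y(t))^*.$$
By (b), the $q$ terms of $\varphi$ have orthogonal supports, so $\tr\varphi^2=1/(q\dim K)$.

Let $\tau=\tau_{\C^d}\otimes\tau_H^{\otimes k}$. The partial trace of $\varphi-\tau_{\C^d}\otimes\tau_H$ over $H$ is zero. Hence the $k$ operators $\varphi_{\mathrm{ref},i}\otimes\tau_H^{\otimes(k-1)}-\tau$ are orthogonal for the Hilbert--Schmidt product, and the Cauchy--Schwarz inequality gives
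$$\|\omega'-\tau\|_1^2\leq d(\dim H)^k\,\|\omega'-\tau\|_2^2\leq\frac{d\dim H}k\tr\varphi^2=\frac{d^2}{kq\eta}.$$
Together with (\ref{choice}), this yields $\|\omega-\tau\|_1\leq(4+d)q^{-1/3}\leq5dq^{-1/3}$.

By Uhlmann's theorem and the Fuchs--van de Graaf inequality, there are an isometry $R$ on Bob's registers and a purification $\zeta$ of $\tau_F$ such that
$$\|R\Theta\,\Phi_{\C^d}-\Phi_{\C^d}\otimes\zeta\|^2\leq5dq^{-1/3},$$
where the output copy of $\C^d$ belongs to Bob. Therefore $R\Theta$ is within $\sqrt5\,dq^{-1/6}$ in operator norm of the isometry $\psi\mapsto\psi\otimes\zeta$. Bob applies $R$, and the players discard the registers of $\zeta$. The error in diamond norm is at most $2\sqrt5\,dq^{-1/6}\leq5d\,2^{-M/6}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Lambda$ be the channel. Realize it by appending $4n$ ancilla qubits, applying a unitary $U$, and keeping $2n$ output qubits.

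Bob uses $n$ EPR pairs to teleport his input to Alice, without yet sending the outcome $y$. Alice then holds the whole input, up to a Pauli operator $\sigma_y$, and there are $N=4^n$ possible values of $y$. She appends the ancillas and prepares a maximally entangled state of two further registers $Q$ and $O$, of $2n$ qubits each. She keeps the first $n$ qubits of $O$ and includes the others in her message.

The input, the ancillas and $Q$ form a system of dimension $d=2^{8n}$. Let $(\Pi_{y,w})_w$ be the Bell measurement on the output qubits and $Q$, conjugated so that it is performed after $U\sigma_y^*$. Its outcomes are strings of $4n$ bits. Put
$$M=\lceil48n+6\log_2(5/\varepsilon)\rceil,$$
and regard the outcomes as elements of $V$. The players run the protocol of Proposition \ref{measure}, which has error at most $\varepsilon$.

For the ideal isometry, Alice reads $w$ from her register, and Bob obtains the same $w$ by measuring $(\Pi_{y,w})_w$. By the teleportation identity, $O$ then holds the output of $\Lambda$ up to a Pauli operator determined by $w$. Each player corrects his or her own qubits of $O$. The error of the real protocol is thus at most $\varepsilon$.

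Since $\ell=2n+1$, the number of EPR pairs is at most
$$n+2(2n+1)(M^2+4M)=O\big(n(n+\log(1/\varepsilon))^2\big).$$
Bob's measurements before the exchange depend only on $n$ and $\varepsilon$, and his message consists of their $2n+2\log_2|G|$ outcome bits.
\end{proof}

Theorem \ref{T2} applies in particular to games. Suppose that a referee sends $n$ qubits to each player, receives $n$ qubits from each, and tests them together with a private register. A one-round position verification scheme on a line is a game of this kind, in which the honest prover holds both questions.

\begin{corollary}
If a single party holding both questions wins such a game with probability $p$, then two players with $O(n(n+\log(1/\varepsilon))^2)$ EPR pairs and one simultaneous exchange win it with probability at least $p-\varepsilon$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T2} to the channel used by the single party.
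\end{proof}

The same bound holds if Alice also receives a classical string of any length which selects the channel. Indeed, Bob does not need the channel before the exchange, and she can forward the string to him.

We close with two questions. We do not know whether $O(n)$ EPR pairs suffice at constant error. We also do not know whether polynomial entanglement is compatible with messages of subexponential length. In our protocol their length is governed by the index of the subgroup $\Gamma_2$, which depends only on $n$ and $\varepsilon$, but which our argument does not estimate.

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem{ADJ} A. Anshu, V. K. Devabathini, R. Jain, \emph{Quantum communication using coherent rejection sampling}, Phys. Rev. Lett. 119 (2017), 120506.

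\bibitem{BK} S. Beigi, R. K\"onig, \emph{Simplified instantaneous non-local quantum computation with applications to position-based cryptography}, New J. Phys. 13 (2011), 093036.

\bibitem{Bogner} K. Bogner, \emph{Linear entanglement suffices for $f$-routing}, arXiv:2611.30947.

\bibitem{BH} M. R. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BCF} H. Buhrman, N. Chandran, S. Fehr, R. Gelles, V. Goyal, R. Ostrovsky, C. Schaffner, \emph{Position-based quantum cryptography: impossibility and constructions}, SIAM J. Comput. 43 (2014), 150--178.

\bibitem{CLM} M. Christandl, F. Leditzky, C. Majenz, G. Smith, F. Speelman, M. Walter, \emph{Asymptotic performance of port-based teleportation}, Comm. Math. Phys. 381 (2021), 379--451.

\bibitem{FGMS} M. Folkertsma, D. Grinko, G. Muuss, F. Speelman, \emph{Perfect non-local quantum computation is impossible}, arXiv:2609.40228.

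\bibitem{GMRS} R. Gitik, M. Mitra, E. Rips, M. Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998), 321--329.

\bibitem{HaW} F. Haglund, D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem{HrW} G. C. Hruska, D. T. Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014), 453--506.

\bibitem{IH} S. Ishizaka, T. Hiroshima, \emph{Asymptotic teleportation scheme as a universal programmable quantum processor}, Phys. Rev. Lett. 101 (2008), 240501.

\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, \emph{MIP$^*$=RE}, arXiv:2001.04383.

\bibitem{JKPP} M. Junge, A. M. Kubicki, C. Palazuelos, D. P\'erez-Garc\'ia, \emph{Geometry of Banach spaces: a new route towards position based cryptography}, Comm. Math. Phys. 394 (2022), 625--678.

\bibitem{JKPV} M. Junge, A. M. Kubicki, C. Palazuelos, I. Villanueva, \emph{On the relation between completely bounded and $(1,cb)$-summing maps with applications to quantum XOR games}, J. Funct. Anal. 283 (2022), 109708.

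\bibitem{May} A. May, \emph{Entanglement cost in non-local quantum computation}, arXiv:2605.02840.

\bibitem{Minasyan} A. Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006), 1090--1100.

\bibitem{MPP} I. M. Moreno-Cuadrado, C. Palazuelos, D. P\'erez-Garc\'ia, \emph{Exponential lower bounds for low-degree strategies in position-based quantum cryptography}, arXiv:2609.35592.

\bibitem{PaVi} C. Palazuelos, T. Vidick, \emph{Survey on nonlocal games and operator space theory}, J. Math. Phys. 57 (2016), 015220.

\bibitem{ReVi} O. Regev, T. Vidick, \emph{Quantum XOR games}, ACM Trans. Comput. Theory 7 (2015), Art. 15.

\bibitem{Sageev} M. Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra 189 (1997), 377--389.

\bibitem{Schreve} K. Schreve, \emph{The strong Atiyah conjecture for virtually cocompact special groups}, Math. Ann. 359 (2014), 629--636.

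\bibitem{Slofstra} W. Slofstra, \emph{Tsirelson's problem and an embedding theorem for groups arising from non-local games}, J. Amer. Math. Soc. 33 (2020), 1--56.

\bibitem{Speelman} F. Speelman, \emph{Instantaneous non-local computation of low T-depth quantum circuits}, TQC 2016, LIPIcs 61, Art. 9.

\bibitem{TFKW} M. Tomamichel, S. Fehr, J. Kaniewski, S. Wehner, \emph{A monogamy-of-entanglement game with applications to device-independent quantum cryptography}, New J. Phys. 15 (2013), 103002.

\bibitem{Vaidman} L. Vaidman, \emph{Instantaneous measurement of nonlocal variables}, Phys. Rev. Lett. 90 (2003), 010402.

\bibitem{Watrous} J. Watrous, \emph{The theory of quantum information}, Cambridge University Press, 2018.

\bibitem{Wise} D. T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004), 150--214.

\end{thebibliography}

\end{document}
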